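# The Moore–Tachikawa conjecture and its multiplicative analogue in all types and all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Moore–Tachikawa scheme of every compact oriented surface, for every reductive group, is a normal affine variety with symplectic singularities. The same proof constructs the quasi-Hamiltonian field theory conjectured by Bălibanu and Mayrand. We deduce Arakawa's conjecture that the genus zero chiral algebras of class S are quasi-lisse. We also extend a theorem of Dias and Ginzburg on transfer varieties from general linear groups to all reductive groups.

## 1. Results

### 1.1 The objects

We work over $\mathbb C$ and treat two cases together.

* **(A)** $G$ is connected reductive and acts on $M=\mathfrak g\cong\mathfrak g^*$.
* **(M)** $G$ is connected semisimple and acts by conjugation on its simply connected cover $M$.

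Put $r=\operatorname{rk}G$ and $D=\dim G-r$. Let $\chi:M\to\mathfrak c=M/\!/G\cong\mathbb A^r$ be the quotient, and let $\kappa:\mathfrak c\to M^{\rm reg}$ be the Kostant or Steinberg section. The stabilizers of the points $\kappa(c)$ form a smooth commutative affine group scheme $J\to\mathfrak c$. The map $P=G\times\mathfrak c\to M^{\rm reg}$, $(h,c)\mapsto h\cdot\kappa(c)$, is a $J$-torsor.

For signs $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$, the *open Moore–Tachikawa variety* is
$$Z_\varepsilon=(G^n\times\mathfrak c)\big/\{(j_i)\in J\times_{\mathfrak c}\dots\times_{\mathfrak c}J:\ \textstyle\prod j_i^{\varepsilon_i}=1\},\qquad Z_\emptyset=J .$$
Let $Y=M\times_{\mathfrak c}\dots\times_{\mathfrak c}M$, with $n$ factors, and let $Y^\circ\subset Y$ be the locus where all entries are regular. The maps $\mu_i=h_i\cdot\kappa(c)$ define a $J$-torsor $p:Z_\varepsilon\to Y^\circ$.

In case (A), $Z_\varepsilon$ is a Hamiltonian symplectic $G^n$-manifold with moment map $(\varepsilon_i\mu_i)$ [GK, Bi, CM1]. In case (M) it is quasi-Hamiltonian with moment map $(\mu_i^{\varepsilon_i})$. This is proved in [BM, §4.3] for adjoint $G$, and the other groups give étale covers. For $n\ge1$ the 2-form pulls back to
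$$\textstyle\sum_i\varepsilon_i\,\omega_P(h_i,c)\tag{1}$$
on $G^n\times\mathfrak c$. Here $\omega_P$ is the restriction to $P$ of the 2-form on $G\times M$, which is $T^*G$ or the quasi-Hamiltonian double. The symplectic form $\omega_J$ on $J$ is also a restriction of this form.

Thus $X_{0,\varepsilon}=\operatorname{Spec}\mathcal O(Z_\varepsilon)$ is a Hamiltonian Poisson or quasi-Poisson scheme [AKM]. To *glue* two punctures $i,i'$ of opposite signs on such a scheme $X$ is to form the reduction
$$\operatorname{Spec}\,(\mathcal O(X)/I)^G .$$
Here $I$ is the ideal of the equation $\mu_i=\mu_{i'}$, and $G$ acts diagonally. Brackets are computed by lifting to invariant functions on $X$. Different gluings commute, because $G$ is reductive.

Let $X_{g,\varepsilon}$ be obtained from $X_{0,\varepsilon(+-)^g}$ by gluing the last $g$ pairs. This is the scheme attached to the connected surface of genus $g$ with signed boundary $\varepsilon$.

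### 1.2 What was known

Moore and Tachikawa [MT] conjectured that there is a two-dimensional topological field theory with values in holomorphic symplectic varieties, sending the circle to $G$ and the disc to $P$. Bălibanu and Mayrand [BM, §4.3] conjectured its quasi-Hamiltonian analogue.

In case (A), Ginzburg–Kazhdan [GK] and Crooks–Mayrand [CM2] constructed the theory with values in affine schemes. In genus zero the following was known.

* In type A, $X_{0,\varepsilon}$ is a Coulomb branch [BFN2], so it has symplectic singularities [Bel].
* For any morphism of reductive groups, Ginzburg [Gi, Theorem 2.1.2] proved that functions on the associated transfer variety form a finitely generated normal domain. Diagonal morphisms give finite generation and normality of $X_{0,\varepsilon}$ in all types.
* Dias and Ginzburg [DG] proved that transfer varieties have symplectic singularities when both groups are products of general linear groups.

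In positive genus the reductions are not transverse, and even reducedness is a problem. For example, $X_{1,\emptyset}$ is the quotient of a scheme of commuting pairs. Reducedness of such quotients was proved by Li, Nadler and Yun [LNY] using Langlands duality. For $SL_2$ the closed surfaces were computed in the physics literature [HM].

In case (M), [BM, CM2] construct the open varieties $Z_\varepsilon$ and prove gluing laws for them. To our knowledge, finite generation was open.

### 1.3 New results

A normal variety has *symplectic singularities* if its smooth locus carries a symplectic form that extends regularly to a resolution [Bea].

**Theorem A.** *In both cases (A) and (M), for every $G$, $g$ and $\varepsilon$:*

1. *The scheme $X_{g,\varepsilon}$ is of finite type, reduced, irreducible and normal. It is flat over $\mathfrak c$ and has dimension $nD+2r$.*
2. *It is Gorenstein with rational singularities. In case (A) its Poisson bracket makes it a variety with symplectic singularities. In case (M) its smooth locus is quasi-Hamiltonian, and it is étale locally isomorphic to varieties with symplectic singularities.*
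3. *Gluing $X_{g,\varepsilon+}$ to $X_{g',-\varepsilon'}$ gives $X_{g+g',\varepsilon\varepsilon'}$, and self-gluing $X_{g,\varepsilon+-}$ gives $X_{g+1,\varepsilon}$, as Hamiltonian (quasi-)Poisson schemes.*
4. *In genus zero the singular locus has codimension at least four, and the singularities are terminal.*

Assign products to disconnected surfaces. The construction is symmetric in the punctures, the disc gives $P$, and the cylinder gives $G\times M$, since $Z_{+-}=G\times M^{\rm reg}$. So Theorem A proves the Moore–Tachikawa conjecture with values in symplectic varieties in Beauville's sense, in every genus. It also proves the conjecture of Bălibanu and Mayrand.

**Corollary B** (Arakawa's conjecture [Ar]). *For every simply connected semisimple $G$ and every $n\geq1$, the associated variety of the genus zero class S chiral algebra $\mathbf V^{\mathcal S}_{G,n}$ has finitely many symplectic leaves. That is, $\mathbf V^{\mathcal S}_{G,n}$ is quasi-lisse.*

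*Proof.* By [Ar], the associated variety is the genus zero variety of [BFN2]. This is the Ginzburg–Kazhdan variety $X_{0,+\dots+}$; see [BFN2, §5] and [Gi, Theorem 2.1.2]. A variety with symplectic singularities has finitely many leaves [Ka]. ∎

**Theorem C.** *For every morphism $H\to K$ of connected reductive groups, the affine transfer variety $\overline{\mathrm{Wh}_{H\to K}}$ of [Gi] has symplectic singularities.*

Theorem C uses Ginzburg's finite generation theorem. The proof of Theorem A uses neither [Gi] nor [LNY], and reproves the special cases that they cover.

**Method.** We filter $\mathcal O(Z_\varepsilon)$ by dominant weights and identify the graded pieces with sections of line bundles on Grothendieck–Springer resolutions. A local cohomology argument reduces this identification to $SL_2$. We then show that the graded pieces remain torsion free under self-gluing, which controls all genera.

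Filtrations by dominant weights were used for finite generation in [BFN1, Gi], and reduction to semisimple rank one in [BFM, BFN1]. Section 5 is analogous to the use of a semi-orthogonal decomposition in [LNY]. Lemma 6.2 is inspired by Bellamy's comparison with the abelian theory [Bel].

## 2. Preliminaries

Write $G=(G'\times T_0)/\Gamma$, with $G'$ simply connected semisimple, $T_0$ a torus and $\Gamma$ finite central. The definitions give
$$X_{g,\varepsilon}=(X'_{g,\varepsilon}\times T^*T_0)/\Gamma,\tag{2}$$
and likewise for $Z_\varepsilon$. Here $\Gamma$ acts through the universal centralizer of $G'\times T_0$. **Until the end of §7 we assume that $G$ is simply connected semisimple**, although auxiliary groups $L$ will be reductive.

Fix opposite Borel subgroups $B^\pm=TU^\pm$, with Weyl group $W$ and weight lattice $\Lambda$. In case (A) put $\mathfrak a=\mathfrak t$ and $d_\alpha=\alpha$. In case (M) put $\mathfrak a=T$ and $d_\alpha=\alpha-1$. Let $R=\mathcal O(\mathfrak a)$ and $\delta=\prod_{\alpha>0}d_\alpha\in R$. Then $\mathfrak c=\mathfrak a/W$, and $R$ is flat over $R^W$. The superscript rs denotes the locus $\delta\ne0$.

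Let $\tilde M^\pm$ be $G\times^{B^\pm}\mathfrak b^\pm$ or $G\times^{B^\pm}B^\pm$. We use the following standard facts; see [Ko, St, Sl].

* $\tilde M^\pm$ has trivial canonical bundle, and $\tilde M^\pm\to\mathfrak a$ is smooth with irreducible fibres.
* $\tilde M^\pm\to M$ is projective. Its fibre over $m$ has dimension $b(m)=\frac12(\dim G_m-r)$.
* The preimage of $M^{\rm reg}$ is $M^{\rm reg}\times_{\mathfrak c}\mathfrak a$, and $\chi$ is smooth on $M^{\rm reg}$.
* Each fibre of $\chi$ has finitely many orbits. Over $\mathfrak c^{\rm rs}$ all points are regular.

The section $\kappa$ therefore gives maps $\mathfrak a\to G/B^\pm$. Since $\operatorname{Pic}\mathfrak a=0$, they lift to $\gamma^\pm:\mathfrak a\to G/U^\pm$. Put $\tilde J=J\times_{\mathfrak c}\mathfrak a$. The formula $j\gamma^\pm=\gamma^\pm\tau(j)$ defines a homomorphism $\tau:\tilde J\to T$.

If $a\in\mathfrak a^{\rm rs}$ and $\kappa(\chi(a))=h\cdot a$, then $\tau(j)=h^{-1}jh$. Hence $\tau$ is independent of the sign, is $W$-equivariant, and identifies $\tilde J$ with $\mathfrak a\times T$ over $\mathfrak a^{\rm rs}$. Write $e^\nu=\nu\circ\tau$ for $\nu\in\Lambda$.

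**Lemma 2.1** (local structure). *Let $s\in\mathfrak a$, and regard the connected reductive group $L=G_s$ as an instance of case (A). There is an affine étale neighbourhood $\mathfrak c'$ of $\chi(s)$, also étale over $\mathfrak c_L$, such that after base change to $\mathfrak c'$*
$$J\cong J_L,\qquad X_{g,\varepsilon}\cong G^n\times^{L^n}X^L_{g,\varepsilon},$$
*and similarly for the torsor $Z_\varepsilon\to Y^\circ$. Over $\mathfrak c'$ we also have $\mathfrak a\cong W\times^{W_L}\mathfrak t$, with $\tau=\tau_L$ on the identity copy of $\mathfrak t$.*

*Proof.* The orbit of $s$ is closed, with normal representation $\mathfrak l$. Luna's slice theorem [Lu] gives $\mathfrak c'$ over which $M\cong G\times^L\mathfrak l$. This identifies the regular loci.

The transporter between $\kappa$ and $\kappa_L$ is a $J$-torsor. After refining $\mathfrak c'$, the two sections are therefore conjugate. This gives the claims for $J$ and $Z_\varepsilon$. The claim for $X_{g,\varepsilon}$ follows by taking functions and gluing, since both operations commute with flat base change.

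Over the rs locus, $\mathfrak a\to\mathfrak c$ is the $W$-torsor of isomorphisms $J_c\to T$ given by conjugation in $G$. It is induced from the corresponding $W_L$-torsor. This identification extends over $\mathfrak c'$, since both sides are the normalization of $\mathfrak c'$ in the same cover. ∎

Let $C\subset\mathfrak c$ be the closed set of points $\chi(s)$ for which $G_s$ has semisimple rank at least two. It has codimension at least two. Outside $C$, Lemma 2.1 and (2) reduce local questions to tori and to $SL_2$ in case (A).

**Lemma 2.2** (capping). *The preimage of $Y^\circ$ in $X_{0,\varepsilon}$ is $Z_\varepsilon$. For the last puncture,*
$$X_{g,\varepsilon\pm}\times_MP\cong X_{g,\varepsilon}\times G.$$
*Consequently the preimage $X^\circ_{g,\varepsilon}$ of $Y^\circ$ is, étale locally on $Y^\circ$, isomorphic to $Y^\circ\times_{\mathfrak c}X_{g,\emptyset}$.*

*Proof.* Global functions commute with flat base change. Since $p$ is affine, this gives the first claim. Pulling back along the smooth map $P\to M$ trivializes the last torsor, so $Z_{\varepsilon\pm}\times_MP=Z_\varepsilon\times G$. Taking functions and gluing gives the second claim. For the third, cap all punctures and choose étale local sections of $G^n\times\mathfrak c\to Y^\circ$. ∎

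**Lemma 2.3** (gluing on the regular locus; compare [BM, CM2]).

*(a) $Z_{\varepsilon+}\times_MZ_{-\varepsilon'}$ is a principal $G$-bundle over $Z_{\varepsilon\varepsilon'}$.*

*(b) The subscheme of $Z_{\varepsilon+-}$ where the last two $\mu_i$ agree is $Z_\varepsilon\times_{\mathfrak c}M^{\rm reg}$.*

*In both cases, restricting $G$-invariant functions to this level set and descending them to the base respects brackets.*

*Proof.* In (a) the fibre product is $(Z_\varepsilon\times_{\mathfrak c}P\times_{\mathfrak c}Z_{\varepsilon'})/J$, where $j$ acts by $(j^{-1},j,j)$. Its quotient by $G$ is $Z_{\varepsilon\varepsilon'}$. In (b) the torsor $P$ cancels against its inverse.

The 2-form on the level set is the pullback of the form on the base. Indeed, choose representatives with $h_i=h_{i'}$. The corresponding terms of (1) cancel, and in case (M) the fusion term vanishes on the level set. If no other puncture remains, use instead the multiplicativity identity $\omega_P(hj,c)-\omega_P(h,c)=\omega_J(j)$.

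The vector field $\{f,\cdot\}$ is characterized by its contraction with the 2-form and its image under the moment map. Both are given by universal formulas in $df$, the action and the moment map [BC, Proposition 3.20]. For $G$-invariant $f$, the terms belonging to the glued group vanish. So this vector field is tangent to the level set, and it projects to the vector field of the descended function. ∎

Part (b) gives a bracket-preserving morphism
$$\beta:Z_\varepsilon\to X_{g,\varepsilon},$$
which is an isomorphism over $\mathfrak c^{\rm rs}$. It is obtained by inserting $h_i=1$ at the glued punctures, and it is compatible with Lemma 2.2.

## 3. Line bundles

Let
$$\tilde Y=\tilde M^{\varepsilon_1}\times_{\mathfrak a}\dots\times_{\mathfrak a}\tilde M^{\varepsilon_n},\qquad \pi:\tilde Y\to Y .$$
The variety $\tilde Y$ is smooth and irreducible, and $\pi$ is projective. Put $\tilde Y^\circ=\pi^{-1}(Y^\circ)=Y^\circ\times_{\mathfrak c}\mathfrak a$ and $\Theta=\tilde Y\setminus\tilde Y^\circ$. The set $\Theta$ lies over $\{\delta=0\}$ and is a proper closed subset of every fibre over $\mathfrak a$. Writing $\Theta_C$ for its part over $C$, we get
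$$\operatorname{codim}\Theta\ge2,\qquad\operatorname{codim}\Theta_C\ge3.\tag{3}$$

For dominant $\lambda$, let $v_\lambda\in V_\lambda$ be a highest weight vector and $v_{-\lambda}\in V_\lambda^*$ a lowest weight vector. Put $u^\pm_\lambda(a)=\gamma^\pm(a)v_{\pm\lambda}$. Then
$$u_\lambda=\textstyle\bigotimes_i h_i\,u_\lambda^{\varepsilon_i}(a)$$
is a nowhere vanishing vector-valued function on $Z_\varepsilon\times_{\mathfrak c}\mathfrak a$, and it transforms under $\tilde J$ by $e^\lambda$. For $n=0$ put $u_\lambda=e^\lambda$.

The $e^\lambda$-eigenfunctions form a line bundle on $\tilde Y^\circ$, generated by the coordinates of $u_\lambda$. It is therefore the restriction of the globally generated line bundle $\mathcal L_\lambda$ on $\tilde Y$ pulled back from the corresponding Borel–Weil bundle on $\prod G/B^{\varepsilon_i}$.

Put $N_\lambda=\Gamma(\tilde Y,\mathcal L_\lambda)$. When $\varepsilon$ is a single sign, write $N_\lambda^\pm$. An $\mathcal O(\mathfrak c)$-module has *no $C$-torsion* if no nonzero element is killed by a power of the ideal of $C$. This property passes to submodules and extensions.

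**Lemma 3.1.**

*(a) $N^\pm_\lambda$ is flat over $R$, and its formation commutes with base change on $\mathfrak a$. Moreover $N_\lambda=\bigotimes_RN_\lambda^{\varepsilon_i}$ and $H^1(\tilde Y,\mathcal L_\lambda)=0$.*

*(b) $N_\lambda$ is generated over $\mathcal O(M^n\times\mathfrak a)$ by the coordinates of $u_\lambda$.*

*(c) $N_\lambda=\Gamma(\tilde Y^\circ,\mathcal L_\lambda)$, and $H^1(\tilde Y^\circ,\mathcal L_\lambda)$ has no $C$-torsion.*

*Proof.* (a) The variety $\tilde M^\pm$ has trivial canonical bundle and is projective and generically finite over the affine variety $M$. Since $\mathcal L_\lambda$ is nef, relative Kawamata–Viehweg vanishing gives $H^{>0}(\tilde M^\pm,\mathcal L_\lambda)=0$. A Čech complex is thus a finite right resolution of $N^\pm_\lambda$ by flat $R$-modules. Flatness, base change and the Künneth formula follow.

(b) By (a) we may take $n=1$, and by symmetry $\varepsilon=+$. By base change and Nakayama's lemma it suffices to treat the fibre over each $a\in\mathfrak a$.

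Put $L=G_a$ and $B_L=B^+\cap L$, and let $\mathcal N_L$ be the nilpotent cone. By Jordan decomposition, using the exponential in case (M), the map from this fibre to $M$ is
$$G\times^LT^*(L/B_L)\longrightarrow G\times^L\mathcal N_L=\chi^{-1}(\chi(a)).$$
By equivariance, generation can be checked on $\mathcal N_L$. Broer's theorem [Br, Proposition 2.6] says that, for dominant $\lambda$, the $\mathcal O(\mathcal N_L)$-module $\Gamma(T^*(L/B_L),\mathcal L_\lambda)$ is generated by $\Gamma(L/B_L,\mathcal L_\lambda)$. The restriction map from $V_\lambda^*$ to this irreducible $L$-module is nonzero, hence onto.

(c) The first claim follows from (3). By (a), $H^1(\tilde Y^\circ,\mathcal L_\lambda)$ embeds in $H^2_\Theta(\tilde Y,\mathcal L_\lambda)$. Since $\tilde Y$ is smooth, (3) gives $\mathcal H^i_\Theta(\mathcal L_\lambda)=0$ for $i<2$. Therefore
$$H^2_\Theta(\tilde Y,\mathcal L_\lambda)=\Gamma(\tilde Y,\mathcal H^2_\Theta(\mathcal L_\lambda)).$$
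The sections supported on $\Theta_C$ form $H^2_{\Theta_C}(\tilde Y,\mathcal L_\lambda)$, which vanishes by (3). Every $C$-torsion class is such a section. ∎

The action of $W$ on $Z_\varepsilon\times_{\mathfrak c}\mathfrak a$ gives an action of the stabilizer $W_\lambda$ on $\mathcal L_\lambda|_{\tilde Y^\circ}$, and hence on $N_\lambda$. It commutes with $G^n$ and with $\mathcal O(Y)$.

## 4. The genus zero coordinate ring

After base change to $\mathfrak a^{\rm rs}$, a local section $f$ of $p_*\mathcal O_{Z_\varepsilon}$ has a weight decomposition $f=\sum_{\nu\in\Lambda}f_\nu$, with $f_{w\nu}=w(f_\nu)$. For a $W$-stable set $S\subset\Lambda$, let $\mathcal F_S\subset p_*\mathcal O_{Z_\varepsilon}$ be the subsheaf of functions whose weights lie in $S$. Since $Y^\circ\to\mathfrak c$ is flat, in an étale local trivialization of $p$ this sheaf is pulled back from the corresponding submodule of $\mathcal O(J)$.

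### 4.1 The group $SL_2$

Take $G=SL_2$ in case (A). Write $\mathfrak a=\{\operatorname{diag}(t,-t)\}$, $c=t^2$ and $\kappa(c)=\left(\begin{smallmatrix}0&1\\c&0\end{smallmatrix}\right)$. Then
$$J=\{y+x\kappa(c):y^2-cx^2=1\},\qquad z:=e^1=y+tx,\qquad u_1^+=(1,t)^{\mathsf T},\qquad u_1^-=(t,1).$$
Let $\mathcal F_{[k]}$ correspond to the set $\{-k,-k+2,\dots,k\}$, with $\mathcal F_{[k]}=0$ for $k<0$.

**Lemma 4.1.** *If $f\in\mathcal F_{[k]}$, every $t^kf_\nu$ is regular. The map $\Gamma(Y^\circ,\mathcal F_{[k]})\to\Gamma(Y^\circ,\mathcal F_{[k]}/\mathcal F_{[k-2]})$ is onto.*

*Proof.* For the first claim we may take $n=0$. The $\mathbb C[c]$-module $\mathcal O(J)$ has basis $1$ and $x^l,x^{l-1}y$ for $l\ge1$. We have $x=(z-z^{-1})/2t$ and $y=(z+z^{-1})/2$. So the two basis elements of degree $l$ have top terms $(2t)^{-l}z^l$ and $t(2t)^{-l}z^l$, which are independent over $\mathbb C[c]$. Thus $\mathcal F_{[k]}$ is spanned by the basis elements of degrees $k,k-2,\dots$, and the first claim follows.

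The second claim is trivial for $k=0$. For $k\ge1$, the map $f\mapsto(2t)^kf_k$ embeds $\mathcal F_{[k]}/\mathcal F_{[k-2]}$ in $\pi_*\mathcal L_k$. Let $\bar u_1$ be the image of $u_1$ under $t\mapsto-t$. Then
$$\mathbf x=(u_1-\bar u_1)/2t,\qquad\mathbf y=(u_1+\bar u_1)/2\tag{4}$$
are regular vector-valued functions on $Z_\varepsilon$, whose images are $u_1$ and $tu_1$. By Lemma 3.1(b), the images of products of $k$ of their coordinates span $N_k$ over $\mathcal O(Y)$. ∎

### 4.2 The filtration

Return to general $G$. Choose a real linear form $\xi$ that is positive on positive roots and injective on $\Lambda$. It orders the dominant weights in a sequence, with $\xi(\lambda)\to\infty$. For dominant $\lambda$ put
$$S_\lambda=\{\nu:\xi(w\nu)\le\xi(\lambda)\text{ for all }w\in W\},\qquad S_{<\lambda}=S_\lambda\setminus W\lambda .$$
Thus $S_{<\lambda}$ is the set attached to the preceding dominant weight, or is empty. Write $\mathcal F_\lambda$ and $\mathcal F_{<\lambda}$ for the corresponding sheaves.

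By convexity and $W$-invariance, $S_\lambda$ meets each coset of $\mathbb Z\alpha$ in an unbroken $s_\alpha$-stable string, possibly empty. For $\alpha>0$ the string through $\lambda$ has endpoints $\lambda$ and $s_\alpha\lambda$.

Put
$$\Delta_\lambda=\prod_{\alpha>0}d_\alpha^{\langle\lambda,\alpha^\vee\rangle},\qquad\sigma_\lambda(f)=\Delta_\lambda f_\lambda,\qquad\mathcal G_\lambda=(\pi_*\mathcal L_\lambda|_{Y^\circ})^{W_\lambda}.$$
The element $\Delta_\lambda$ is $W_\lambda$-invariant, and $\Delta_{\lambda+\lambda'}=\Delta_\lambda\Delta_{\lambda'}$.

**Proposition 4.2.** *There is an exact sequence $0\to\mathcal F_{<\lambda}\to\mathcal F_\lambda\xrightarrow{\sigma_\lambda}\mathcal G_\lambda\to0$ on $Y^\circ$.*

*Proof.* By local triviality and flatness we may take $n=0$. Then $\mathcal G_\lambda=R^{W_\lambda}e^\lambda$. The kernel of $\sigma_\lambda$ is $\mathcal F_{<\lambda}$, because $f_{w\lambda}=w(f_\lambda)$.

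*The image is contained in $\mathcal G_\lambda$.* Let $f\in\mathcal F_\lambda$. We claim that the pole order of $f_\nu$ along a component of $\{d_\alpha=0\}$ is less than the number of elements of $S_\lambda\cap(\nu+\mathbb Z\alpha)$.

This claim is $W$-equivariant, so it can be checked on the identity copy in Lemma 2.1, with $L$ of semisimple rank one. There the only possible pole is along $t=0$, the fixed divisor of the reflection of $L$. The claim follows from (2) and Lemma 4.1, applied to each string. In particular $\Delta_\lambda f_\lambda$ is regular. It is also $W_\lambda$-invariant.

*Surjectivity.* For a root $\alpha$ and $k\in\mathbb Z$, the operator $e^{k\alpha}s_\alpha$ reflects weights in the hyperplane $\langle\cdot,\alpha^\vee\rangle=k$. The operator $d_\alpha^{-1}(1-e^{k\alpha}s_\alpha)$ preserves $\mathcal O(\tilde J)=\mathcal O(J)\otimes_{R^W}R$. For $k=0$ this holds because it preserves $R$. In general, conjugate by $e^{k\eta}$, where $\langle\eta,\alpha^\vee\rangle=1$.

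Choose a small, generic, strictly dominant $o\in\Lambda_{\mathbb R}$. The segment from $o$ to $\lambda$ crosses the hyperplanes
$$\langle\cdot,\alpha^\vee\rangle=k,\qquad\alpha>0,\quad0<k<\langle\lambda,\alpha^\vee\rangle,$$
at distinct interior points. Number them in order, starting from $o$. Let $r_1,\dots,r_l$ be the reflections and $\partial_1,\dots,\partial_l$ the corresponding operators. Put $\phi=\partial_1\cdots\partial_le^\lambda\in\mathcal O(\tilde J)$.

In the expansion of $\phi$, the term with no reflection is $\delta_\lambda\Delta_\lambda^{-1}e^\lambda$, where $\delta_\lambda=\prod_{\langle\lambda,\alpha^\vee\rangle>0}d_\alpha$. Every other term has weight $\nu=r_{i_1}\cdots r_{i_q}\lambda$ with $i_1<\dots<i_q$. This is the endpoint of the path obtained by folding the segment at these crossings.

The folded path has the same length as the segment and is not straight. Hence
$$|\nu-o|<|\lambda-o|\le|w\lambda-o|\quad\text{for all }w\in W,$$
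so $\nu\notin W\lambda$. Also, $\nu-o$ lies in the convex hull of $W(\lambda-o)$. For small $o$ this forces $\nu\in S_\lambda$, since the values of $\xi$ on dominant weights are discrete. Thus $\nu\in S_{<\lambda}$.

Finally, the operator $f\mapsto\sum_ww(f/\delta)$ maps $R$ to $R^W$, because anti-invariants are divisible by the Weyl denominator. So it maps $\mathcal O(\tilde J)$ to $\mathcal O(J)$. For $\psi\in R^{W_\lambda}$, apply it to $\psi(\delta/\delta_\lambda)\phi$. The result lies in $\mathcal F_\lambda$, and $\sigma_\lambda$ sends it to $|W_\lambda|\,\psi e^\lambda$. ∎

The variety $Y^\circ$ is not affine in general. The main step is that the sequence nevertheless stays exact on global sections.

**Proposition 4.3.** *The map $\sigma_\lambda:\Gamma(Y^\circ,\mathcal F_\lambda)\to N_\lambda^{W_\lambda}$ is onto.*

*Proof.* We first show that the cokernel is supported on $C$. Apply Lemma 2.1 at a point outside $C$. Over $\mathfrak c'$ our sheaves are induced from the sheaves for $L$ with the same sets of weights. Their global sections are obtained from those for $L$ by flat base change and the exact functor $(\mathcal O(G^n)\otimes-)^{L^n}$. So it suffices to prove surjectivity of $\Gamma(\mathcal F_{S_\lambda})\to\Gamma(\mathcal F_{S_\lambda}/\mathcal F_{S_{<\lambda}})$ for $L$.

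If $L$ is a torus, the filtration splits. Otherwise let $\alpha$ be its root. By (2), each sheaf is a direct sum, over $\alpha$-strings, of pullbacks of the sheaves $\mathcal F_{[k]}$. A line meets $W\lambda$ in at most two points. So passing from $S_{<\lambda}$ to $S_\lambda$ either leaves a summand unchanged or replaces $\mathcal F_{[k-2]}$ by $\mathcal F_{[k]}$. Lemma 4.1 gives the required surjectivity.

We now prove, by induction on $\lambda$, both the proposition and that $H^1(Y^\circ,\mathcal F_\lambda)$ has no $C$-torsion. The cokernel of $\sigma_\lambda$ is supported on $C$ and embeds in $H^1(Y^\circ,\mathcal F_{<\lambda})$. By induction it is zero. Hence
$$0\to H^1(Y^\circ,\mathcal F_{<\lambda})\to H^1(Y^\circ,\mathcal F_\lambda)\to H^1(Y^\circ,\mathcal G_\lambda)$$
is exact. The last term is a direct summand of $H^1(\tilde Y^\circ,\mathcal L_\lambda)$, so it has no $C$-torsion by Lemma 3.1(c). This completes the induction. ∎

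**Corollary 4.4.** *The algebra $A=\mathcal O(Z_\varepsilon)$ is finitely generated. The fibre of $X_{0,\varepsilon}\to Y$ over $(m_1,\dots,m_n)$ has dimension at most $r+\sum b(m_i)$.*

*Proof.* We have $S_\lambda+S_{\lambda'}\subset S_{\lambda+\lambda'}$, and $\lambda$ is the unique maximum of $\xi$ on $S_\lambda$. So the filtration $A_\lambda=\Gamma(Y^\circ,\mathcal F_\lambda)$ and the symbols $\sigma_\lambda$ are multiplicative. By Proposition 4.3,
$$\operatorname{gr}A=\bigoplus_\lambda N_\lambda^{W_\lambda}\ \subset\ N:=\bigoplus_\lambda N_\lambda .$$

The algebra $N$ is the ring of functions on the rank $r$ vector bundle $\mathbb V\to\tilde Y$ dual to $\bigoplus\mathcal L_{\varpi_i}$, where the $\varpi_i$ are the fundamental weights. These line bundles are globally generated, so $\mathbb V$ is proper over an affine variety. Hence $N$ is finitely generated and $\mathbb V\to\operatorname{Spec}N$ is onto.

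Each $f\in N_\lambda$ is a root of $\prod_{w\in W_\lambda}(\mathsf T-wf)$, whose coefficients lie in $\operatorname{gr}A$. So $N$ is finite over $\operatorname{gr}A$. By the Artin–Tate lemma, $\operatorname{gr}A$ is finitely generated. By induction along the filtration, so is $A$.

Let $\mathfrak m\subset\mathcal O(Y)$ be the ideal of $(m_i)$. Since $\mathbb V\to\operatorname{Spec}\operatorname{gr}A$ is onto, the algebra $\operatorname{gr}A/\mathfrak m\operatorname{gr}A$ has dimension at most $e=r+\sum b(m_i)$. Its graded pieces are finite dimensional, and those with $\xi(\lambda)\le d$ have total dimension $O(d^e)$. It surjects onto $\operatorname{gr}(A/\mathfrak mA)$. So $A/\mathfrak mA$ has growth $O(d^e)$, and hence dimension at most $e$. ∎

## 5. All genera: reducedness and normality

The next lemma computes the effect of one handle on a graded piece.

**Lemma 5.1.** *The $R$-module $E_\lambda=(N^+_\lambda\otimes_{\mathcal O(M\times\mathfrak a)}N^-_\lambda)^G$ is free of rank one. It is generated by the contraction $\langle hu_\lambda^+,h'u_\lambda^-\rangle$.*

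*Proof.* By Lemma 3.1(b), $E_\lambda$ is a quotient of $E'=(V_\lambda^*\otimes N_\lambda^-)^G$. The module $E'$ is finite over $\mathcal O(M\times\mathfrak a)^G$, which acts through $R$. It is flat over $R$ by Lemma 3.1(a).

Over $a\in\mathfrak a^{\rm rs}$ the fibre of $\tilde M^-$ is $G/T$. By Frobenius reciprocity, the rank of $E'$ is the multiplicity of the weight $\lambda$ in $V_\lambda$, which is one. The element $h'u^-_\lambda$ of $E'$ is nonzero in every fibre. So it freely generates $E'$, and its image in $E_\lambda$ is the contraction.

Evaluation at $h=h'=1$ defines a map $E_\lambda\to R$. It sends the contraction to $\langle u_\lambda^+,u_\lambda^-\rangle$. This function is nonzero on $\mathfrak a^{\rm rs}$, where the two Borel subgroups are opposite. Hence $E'\to E_\lambda$ is injective. ∎

**Proposition 5.2.** *The ring $\mathcal O(X_{g,\varepsilon})$ is a finitely generated domain, flat over $\mathcal O(\mathfrak c)$. Its local cohomology along $Y\setminus Y^\circ$ vanishes in degrees $0$ and $1$.*

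*Proof.* Finite generation follows from Corollary 4.4 and Hilbert's theorem on invariants.

Use hats for the objects attached to $\varepsilon(+-)^g$. For an equivariant $\mathcal O(\hat Y)$-module $Q$, put $\operatorname{Red}Q=(Q/IQ)^{G^g}$, where $I$ is the ideal of the $g$ gluing equations. This functor is right exact and commutes with direct limits, and $\mathcal O(X_{g,\varepsilon})=\operatorname{Red}\hat A$. By Lemmas 3.1(a) and 5.1,
$$\operatorname{Red}\hat N_\lambda=N_\lambda\otimes_RE_\lambda^{\otimes g}\cong N_\lambda .$$
Hence $\operatorname{Red}(\hat N_\lambda^{W_\lambda})$ is a direct summand of the $\mathcal O(Y)$-module $N_\lambda$. By Lemma 3.1(a) and (c), it is flat over $\mathcal O(\mathfrak c)$ and has the stated vanishing of local cohomology.

We show by induction that $\operatorname{Red}\hat A_\lambda$ has these two properties as well. Proposition 4.3 gives an exact sequence
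$$\operatorname{Red}\hat A_{<\lambda}\to\operatorname{Red}\hat A_\lambda\to\operatorname{Red}(\hat N_\lambda^{W_\lambda})\to0.\tag{5}$$
Over $\mathfrak c^{\rm rs}$ the weight decomposition splits the filtration, equivariantly and $\mathcal O(\hat Y)$-linearly. So the first map in (5) is injective over $\mathfrak c^{\rm rs}$. Its source is torsion free by induction, so it is injective. Both properties pass to extensions and to direct limits.

By flatness, $\mathcal O(X_{g,\varepsilon})$ embeds in its localization over $\mathfrak c^{\rm rs}$. Via $\beta$, this is the ring of functions on an open subset of the smooth irreducible variety $Z_\varepsilon$. So it is a domain. ∎

In particular $X_{g,\varepsilon}$ has dimension $nD+2r$. Moreover $\mathcal O(X_{g,\varepsilon})=\mathcal O(X_{g,\varepsilon}^\circ)$, and the complement of $X^\circ_{g,\varepsilon}$ has codimension at least two.

**Lemma 5.3.** *For $SL_2$ in case (A), $X_{g,\emptyset}$ is the normal surface*
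$$y^2-cx^2=(-4c)^g .$$
*The rational form $dt\wedge dz/z$ is a nowhere vanishing regular form on its smooth locus.*

*Proof.* Contract each glued pair of tensor factors in $u_1$, $\mathbf x$ and $\mathbf y$ from (4), and call the results $v$, $x$ and $y$. By Lemma 5.1, the last term of (5) is $\mathbb C[c]$ in weight zero and $\mathbb C[t]v^k$ in weight $k\ge1$. Up to scalars, $v^k$ and $tv^k$ are the symbols of $x^k$ and $x^{k-1}y$. So $c,x,y$ generate the ring.

Since $\langle u_1^+,u_1^-\rangle=2t$, pulling back by $\beta$ gives
$$y+tx=(2t)^gz,\qquad y-tx=(-2t)^gz^{-1}.$$
The equation follows. It defines an irreducible surface with isolated singularities, which is therefore normal and equal to $X_{g,\emptyset}$. The same formulas give $dc\wedge dx/2y=dt\wedge dz/z$. The left side is the residue form of the hypersurface. ∎

For $g\ge2$ this is the $D_{g+1}$ singularity, in agreement with [HM].

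**Proof of Theorem A(1).** Only normality remains. Over $\mathfrak c\setminus C$, the variety $X_{g,\emptyset}$ is normal by Lemma 2.1, (2) and Lemma 5.3. By flatness it has depth at least two along the preimage of $C$. So it is normal.

By Lemma 2.2, $X^\circ_{g,\varepsilon}$ is then normal. Its ring of functions, which equals $\mathcal O(X_{g,\varepsilon})$, is therefore integrally closed. ∎

## 6. Singularities

A *volume form* means a nowhere vanishing regular top form. Choose a relative volume form on $M^{\rm reg}\to\mathfrak c$. By (3), its pullback extends to a relative volume form on $\tilde M^\pm\to\mathfrak a$. Taking products gives a relative volume form $\Omega_{Y/\mathfrak c}$ on $Y^\circ$, whose pullback extends over $\tilde Y\to\mathfrak a$.

Choose a translation-invariant volume form $\Omega_J$ on the total space of $J$. Such a form exists because $\mathfrak c$ is an affine space. Over any étale $\mathfrak c'$ it is unique up to a unit of $\mathcal O(\mathfrak c')$. The formula
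$$\Omega=\Omega_{Y/\mathfrak c}\wedge\Omega_J,$$
in local trivializations of $p$, defines a volume form on $Z_\varepsilon$. Via $\beta$ we regard it as a rational form on $X_{g,\varepsilon}$. Let $\Omega_T$ be an invariant volume form on $T$.

**Lemma 6.1.**

*(a) The divisor of $\Omega$ on $X_{g,\varepsilon}$ is zero.*

*(b) The variety $Z_\varepsilon\times_{\mathfrak c}\mathfrak a$ is birational over $\tilde Y$ to $\tilde Y\times T$. The pullback of $\Omega$ is $\Omega_{\tilde Y}\wedge\Omega_T$, for a volume form $\Omega_{\tilde Y}$ on $\tilde Y$.*

*Proof.* Work first outside $C$, in the local model of Lemma 2.1. If $L$ is a torus, $\Omega_J$ is a unit times the standard form on $T^*T$. In semisimple rank one, Lemma 5.3 for $g=0$ shows that $\Omega_J$ is, up to a unit from the base, the product of $dt\wedge dz/z$ and the standard form on $T^*T_0$.

By Lemma 5.3 this product has zero divisor on $X_{g,\emptyset}^{SL_2}\times T^*T_0$. The group $\Gamma$ preserves it, so the quotient by $\Gamma$ is unramified in codimension one. Thus $\Omega_J$ has zero divisor on $X_{g,\emptyset}$ outside the preimage of $C$, which has codimension at least two. Lemma 2.2 and Proposition 5.2 now give (a) for all $\varepsilon$.

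By invariance, the pullback of $\Omega_J$ to $\tilde J$ is $\Omega_{\mathfrak a}\wedge\tau^*\Omega_T$ for a rational top form $\Omega_{\mathfrak a}$ on $\mathfrak a$. The same local description shows that $\Omega_{\mathfrak a}$ has zero divisor. Over $\mathbb C(\tilde Y)$ our torsor is a torsor under the split torus $T$, so it is trivial. This gives (b), with $\Omega_{\tilde Y}=\Omega_{Y/\mathfrak c}\wedge\Omega_{\mathfrak a}$. ∎

**Lemma 6.2.** *Let $X$ be a normal variety, and let $\Omega$ be a rational top form on $X$ with zero divisor. Let $X\to Y$ be dominant with smooth generic fibre. Let $\tilde Y$ be a smooth variety, proper over $Y$, with a volume form $\Omega_{\tilde Y}$. Suppose that a dominant generically finite rational map $\tilde Y\times T\dashrightarrow X$ over $Y$ pulls $\Omega$ back to $\Omega_{\tilde Y}\wedge\Omega_T$. Then $X$ is Gorenstein with rational singularities.*

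*Proof.* Let $v$ be a divisorial valuation with centre on $X$. Its log discrepancy is the integer $a(v)=1+\operatorname{ord}_v\Omega$. Choose a divisorial valuation $v'$ of $\mathbb C(\tilde Y\times T)$ above $v$, with ramification index $e$. The ramification formula gives $1+\operatorname{ord}_{v'}\Omega=e\,a(v)$.

The valuation $v'$ has a centre on $Y$. By properness it has a centre on $\tilde Y\times(\mathbb P^1)^r$. On this smooth variety, $\Omega$ has no zeros and has simple poles exactly along the normal crossing boundary. Hence $a(v)\ge0$, and equality is possible only if the centre of $v'$ is a boundary stratum.

Every boundary stratum dominates $Y$. So in the case of equality $v$ is trivial on $\mathbb C(Y)$, and its centre lies in the generic fibre of $X\to Y$. But $X$ is smooth there, which forces $a(v)\ge1$.

Thus $a(v)\ge1$ for every $v$, and $X$ has canonical singularities. These are rational, hence Cohen–Macaulay [KM, Theorems 5.22 and 5.10]. Since $K_X\sim0$, the variety $X$ is Gorenstein. ∎

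By Lemmas 6.1 and 6.2, $X_{g,\varepsilon}$ is Gorenstein with rational singularities.

**Lemma 6.3.** *The bracket is nondegenerate on the smooth locus of $X_{g,\varepsilon}$.*

*Proof.* Let $Q$ be a smooth Hamiltonian (quasi-)Poisson $G^n$-variety, with bivector $\Pi$ and moment map $\Phi$. Trivialize $T^*M^n$ by $\mathfrak g^n$. Up to sign conventions, the moment map condition reads $\Pi^\sharp\Phi^*\eta=(s\eta)_Q$, where $s=1$ in case (A) and $s=\frac12(1+\operatorname{Ad}_\Phi)$ in case (M). So we have a complex
$$\mathfrak g^n\longrightarrow T^*Q\oplus\mathfrak g^n\longrightarrow TQ,\qquad\eta\mapsto(\Phi^*\eta,-s\eta),\qquad(\alpha,\zeta)\mapsto\Pi^\sharp\alpha+\zeta_Q .$$

The first map is injective on fibres. This is clear in case (A). In case (M), $\Phi^*\eta=0$ implies by equivariance that $\operatorname{Ad}_\Phi\eta=\eta$, so $s\eta=\eta$.

Nondegeneracy means that the second map is onto. The determinant of the induced map from the cokernel of the first map to $TQ$ is a section $\theta$ of $K_Q^{-2}$. It vanishes exactly at the degenerate points.

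On $Z_\varepsilon$ the function $\theta\,\Omega^2$ is therefore a unit. All units on $Z_\varepsilon$ are constant. For $n\ge1$, pull back to $G^n\times\mathfrak c$. For $n=0$, a unit has a single weight, which is $W$-invariant and hence zero, so the unit comes from $\mathfrak c$.

Since $\beta$ preserves brackets, $\theta$ is a nonzero constant multiple of $\Omega^{-2}$ on the smooth locus of $X_{g,\varepsilon}$ as well. By Lemma 6.1(a) it vanishes nowhere. ∎

## 7. Gluing and the end of the proof of Theorem A

Suppose that all but one of the $\mu_i$ are regular at a point of $X_{0,\varepsilon}$. Capping those punctures leaves $X_{0,\pm}=P$, so the remaining one is regular too. Thus:

$(*)$ *At every point of $X_{0,\varepsilon}\setminus Z_\varepsilon$, at least two of the $\mu_i$ are nonregular.*

Fix $c\in\mathfrak c$ and, for each $i$, an orbit in $\chi^{-1}(c)$ of dimension $D-2b_i$. There are finitely many choices of orbits. By Corollary 4.4, the part of $X_{0,\varepsilon}$ over their product has dimension at most $nD+r-\sum b_i$.

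Outside $Z_\varepsilon$ we have $\sum b_i\ge2$, and $c$ lies in a hypersurface. Hence
$$\operatorname{codim}(X_{0,\varepsilon}\setminus Z_\varepsilon)\ge3.\tag{6}$$

**Proof of Theorem A(3).** The self-gluing law holds by definition. Since gluings commute, it suffices to prove the other law for $g=g'=0$. Let $n$ be the length of $\varepsilon\varepsilon'$, and put
$$F=X_{0,\varepsilon+}\times_MX_{0,-\varepsilon'},\qquad F^\circ=Z_{\varepsilon+}\times_MZ_{-\varepsilon'} .$$
The scheme $F$ is locally cut out by $\dim G$ equations in a Cohen–Macaulay variety. Its expected dimension is $(n+1)D+3r$. By Lemma 2.3(a), this is the dimension of $F^\circ$.

Fix $c$, an orbit of dimension $D-2b$ for the glued puncture, and orbits of dimensions $D-2b_i$ for the others. By Corollary 4.4, the corresponding part of $F$ has dimension at most
$$(D-2b)+\sum(D-2b_i)+\Big(2r+2b+\sum b_i\Big)=(n+1)D+2r-\sum b_i .$$
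Outside $F^\circ$, property $(*)$ gives $\sum b_i\ge1$, and $c$ lies in a hypersurface. So $\dim(F\setminus F^\circ)\le(n+1)D+3r-2$.

Therefore $F$ has the expected dimension, is Cohen–Macaulay, and satisfies $\mathcal O(F)=\mathcal O(F^\circ)$. Lemma 2.3 now gives
$$\mathcal O(F)^G=\mathcal O(Z_{\varepsilon\varepsilon'}),$$
compatibly with brackets, actions and moment maps. ∎

**General $G$.** We now drop the assumption that $G$ is simply connected semisimple. Parts (1) and (3) of the theorem, and the bound (6), pass directly through formula (2).

The group $\Gamma$ preserves the volume form, so the quotient map in (2) is unramified in codimension one. The quotient thus has trivial canonical class. It has rational singularities, being a finite quotient of a variety with rational singularities, and so it is Gorenstein. The section $\theta$ is nonzero in codimension one, hence on the whole smooth locus.

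**Proof of Theorem A(2).** Namikawa [N1, Theorem 6] proved that a variety with rational Gorenstein singularities and a symplectic form on its smooth locus has symplectic singularities. This settles case (A).

In case (M), a nondegenerate Hamiltonian quasi-Poisson manifold is quasi-Hamiltonian [AKM, Theorem 10.3]. Lemma 2.1 holds with the same proof for every $G$ in case (M). It shows that $X_{g,\varepsilon}$ is étale locally $\mathbb A^{n\dim G/L}\times X^L_{g,\varepsilon}$. Since $\dim G/L$ is even, case (A) finishes the proof. ∎

**Proof of Theorem A(4).** By (6), the singular locus of $X_{0,\varepsilon}$ has codimension at least three. The singular locus of a symplectic singularity has no component of codimension three, and the singularity is terminal exactly when this locus has codimension at least four [N2]. These properties are étale local, so part (2) gives the result in both cases. ∎

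## 8. Proof of Theorem C

A morphism $\rho:H\to K$ induces compatible maps $\mathfrak t_H\to\mathfrak t_K$ and $\mathfrak c_{\check H}\to\mathfrak c_{\check K}$, where checks denote Langlands dual groups. It also induces a homomorphism $\rho^*J_{\check K}\to J_{\check H}$. Pull back the torsor $P$ of $\check K$ and push it out along this homomorphism. The result is a $J_{\check H}$-torsor
$$Z_\rho\longrightarrow Y^\circ=\mathfrak c_{\check H}\times_{\mathfrak c_{\check K}}\check{\mathfrak k}^{\rm reg}.$$
By [Gi, §1.2 and Theorem 2.1.2], $Z_\rho$ is a smooth quasi-affine symplectic variety, and $\mathcal O(Z_\rho)$ is a finitely generated normal domain. The transfer variety $\mathrm{Wh}_{H\to K}$ is this variety for the graph embedding $H\to H\times K$. We show that $X=\operatorname{Spec}\mathcal O(Z_\rho)$ has symplectic singularities for every $\rho$.

The open subset $Z_\rho\subset X$ has the same functions as $X$, so its complement has codimension at least two. The symplectic form therefore extends nondegenerately to the smooth locus of $X$. The volume form $\Omega=\Omega_{Y/\mathfrak c}\wedge\Omega_{J_{\check H}}$ on $Z_\rho$ has zero divisor on $X$.

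Put
$$Y=\mathfrak c_{\check H}\times_{\mathfrak c_{\check K}}\check{\mathfrak k},\qquad\tilde Y=\mathfrak t_H\times_{\mathfrak t_K}\tilde M^+,$$
where $\tilde M^+$ is the Grothendieck–Springer resolution for $\check K$. Then $\tilde Y$ is smooth, irreducible and proper over $Y$. It contains $Y^\circ\times_{\mathfrak c_{\check H}}\mathfrak t_H$ as a dense open subset. The generic fibre of $X\to Y$ is that of $Z_\rho\to Y^\circ$, so it is smooth.

By base change from $\tilde M^+\to\mathfrak t_K$, the form $\Omega_{Y/\mathfrak c}$ extends to a relative volume form on $\tilde Y\to\mathfrak t_H$. The proof of Lemma 6.1(b), applied to $J_{\check H}$, shows that $\Omega$ pulls back to $\Omega_{\tilde Y}\wedge\Omega_T$ on $\tilde Y\times T$, where $T$ is the maximal torus of $\check H$. Lemma 6.2 and [N1, Theorem 6] finish the proof. ∎

When $H$ is a maximal torus of $K$, this $X$ is the affine closure of $T^*(\check K/U)$, and we recover Gannon's theorem [Ga] that it has symplectic singularities.
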